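# Finite energy implies pathwise uniqueness for singular degenerate SDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove pathwise uniqueness for degenerate SDEs whose drift has no regularity in the noisy variable. The integrability assumption is only that the drift and a pointwise gradient of the diffusion coefficient are almost surely square integrable in time along the solutions. No Serrin-type condition, smallness or hypoellipticity is used, and the exponent 2 is optimal. In particular, for any Borel $b$, every weak solution of $dY=b(t,Y)dt+dW$ with $\int_0^T|b(t,Y_t)|^2dt<\infty$ is strong. We deduce strong well-posedness for Kato-class and supercritical coefficients, and exponential ergodicity in the Kato class.

## 1. Introduction and results

Let $d_1\ge0$, $d\ge1$ and $n=d_1+d$. For $U=(X,Y)\in\mathbb R^{d_1}\times\mathbb R^d$ consider
$$dX_t=F(t,U_t)\,dt,\qquad dY_t=G(t,U_t)\,dt+\sigma(t,U_t)\,dW_t. \tag{1}$$
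The coefficients are Borel, $W$ is an $m$-dimensional Brownian motion, and $a=\sigma\sigma^*$.

### Previous results

Ren, Grothaus and Wang [RGW] prove strong well-posedness up to explosion when $G=G_0(t,x,y)+b(t,y)$ and $\sigma=\sigma(t,y)$. They assume that $F$ and $G_0$ are locally Lipschitz, and that $\sigma$ is bounded, uniformly elliptic and uniformly continuous. They also assume that $b$ and $\nabla\sigma$ are controlled in localized $L^q_tL^p_y$ spaces with $p,q>2$ and $d/p+2/q<1$. Under Lyapunov and small-set conditions they obtain exponential ergodicity.

Veretennikov [V] lets the rough drift depend on $x$, but requires bounded coefficients with two bounded $x$-derivatives. Under hypoellipticity, about $2/3$ of a derivative in $x$ suffices, together with Hölder–Dini continuity or subcritical integrability [C, WZ, Z].

For nondegenerate equations ($d_1=0$), the subcritical theorem of Krylov and Röckner [KR] has been extended to critical Lebesgue, Morrey and form-bounded classes [RZ, K, KM, BK]. Most recently, Luo and Zhao [LZ] proved strong existence and conditional pathwise uniqueness when $b$ and $\nabla\sigma$ have sufficiently small form bounds. They also constructed an additive-noise equation with $|b(t,y)|\le Ct^{-1/2}$ that has a weak solution but no strong solution. Other counterexamples are in [HR].

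### The main theorem

Write $B_R$ for the closed ball of radius $R$ about the origin.

**Assumption (H).** There is a Borel function $g:[0,\infty)\times\mathbb R^n\to[1,\infty]$ with the following property. For each $R\ge1$ there is $K=K_R$ such that, for $t\le R$ and $u=(x,y)$, $u'=(x',y')$ in $B_R$:

- **(H1)** $|F(t,u)|\le K$, $\ |F(t,u)-F(t,u')|\le K|u-u'|$, and $K^{-1}\mathrm{Id}\le a(t,u)\le K\,\mathrm{Id}$.
- **(H2)** $|\sigma(t,u)-\sigma(t,u')|\le K|u-u'|\,(g(t,u)+g(t,u'))$.
- **(H3)** $|G(t,u)|\le Kg(t,u)$. If $y=y'$, then also
$$|G(t,u)-G(t,u')|\le K|x-x'|\,(g(t,u)^2+g(t,u')^2).$$

No regularity of $G$ in $y$ is assumed. For Sobolev $\sigma$, (H2) holds when $g$ dominates the local maximal function of $|\nabla\sigma|$ and is infinite on an exceptional null set [H].

A solution on $[0,\tau]$ has **finite energy** if $\int_0^\tau g(t,U_t)^2dt<\infty$ almost surely. For two solutions $U,U'$ put $\gamma_t=g(t,U_t)+g(t,U'_t)$.

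**Theorem 1.** Assume (H). Let $U,U'$ solve (1) on $[0,\tau]$, where $\tau$ is a finite stopping time, on the same filtered space and with the same Brownian motion.

1. If both have finite energy and $U_0=U_0'$, then $U=U'$ on $[0,\tau]$ almost surely. Consequently every finite-energy weak solution on a deterministic interval is strong, and its law is determined by its initial law.
2. Suppose that $\tau\le R$, that both solutions lie in $B_R$ on $[0,\tau)$, and that $E\int_0^\tau\gamma_t^2dt\le M$. If $2\le i<J$ are integers and $|U_0-U_0'|\le2^{-J}$, then
$$P\Big(\sup_{t\le\tau}|U_t-U'_t|\ge2^{-i}\Big)\le C\sqrt{\frac{1+M}{\log(J/i)}}. \tag{2}$$
Here $C$ depends only on $R$, $K_R$ and the dimensions.

To our knowledge, Theorem 1 is new even for $dY=b(t,Y)dt+dW$. In that case (H) holds for **every** Borel $b$, with $g=1+|b|$. Uniqueness in law among finite-energy solutions is then classical, by Girsanov's theorem. The new assertion is pathwise uniqueness.

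### Consequences

The first consequence reaches supercritical coefficients. Let $\mathcal L_t=F\cdot\nabla_x+G\cdot\nabla_y+\frac12a:\nabla_y^2$.

**Corollary 2.** Assume (H). Let $(\mu_t)_{t\le T}$ be a weakly continuous family of probability measures solving $\partial_t\mu_t=\mathcal L_t^*\mu_t$, with
$$\int_0^T\!\!\int(|F|+|G|+|a|+g^2)\,d\mu_t\,dt<\infty .$$
Then (1) with initial law $\mu_0$ has a strong solution with marginals $\mu_t$, unique among finite-energy solutions.

In particular, let $b\in L^2([0,T]\times\mathbb R^d)$ be divergence free. Then, for almost every starting point, $dY=b(t,Y)dt+dW$ has a unique finite-energy solution, and this solution is strong.

For existence from every starting point we use a Kato condition.

**Assumption (K).** The functions $\sigma$ and $g$ do not depend on $x$. The ellipticity bound and (H2) hold with a constant independent of $R$. For all $c,T>0$,
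$$\lim_{h\downarrow0}\ \sup_{s\le T,\;y}\int_0^h\!\!\int t^{-d/2}e^{-c|z-y|^2/t}g(s+t,z)^2\,dz\,dt=0 .$$

**Theorem 3.** Under (H) and (K), equation (1) has a strong solution up to its explosion time from every starting point. It has finite energy on compact intervals before explosion, and it is pathwise unique in that class.

This contains the well-posedness up to explosion in [RGW]. Take $g=1+|b|+\mathcal M_{\rm loc}|\nabla\sigma|$, where $\mathcal M_{\rm loc}$ is the local maximal operator. Hölder's inequality and $d/p+2/q<1$ give (K). In that setting all solutions have finite energy before explosion, by the Khasminskii estimate of [RGW, §2].

The inclusion is strict:

- The singular drift may depend on $x$.
- Condition (K) allows any $g=g(t)\in L^2_{\rm loc}$.
- In every dimension, (K) allows
$$g(y)=1+|y_1|^{-1/2}\,\big|\log|y_1|\big|^{-1}1_{|y_1|<1/2},$$
which belongs to no $L^p_{\rm loc}$ with $p>2$.

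**Theorem 4.** Assume (H) and (K), with time-independent coefficients and $g$. Let $G=G_0+b$, where $G_0$ is locally Lipschitz and $|b(x,y)|\le Cg(y)$. Let $\mathcal L^0$ and $P^0_t$ be the generator and semigroup for $b=0$. Suppose that some $C^2$ function $\mathcal V\ge1$ with compact sublevel sets satisfies
$$\mathcal L^0\mathcal V\le C_0-c_0\big(\mathcal V+|\nabla_y\mathcal V|^2+|G_0|^2\big),\qquad c_0>0. \tag{3}$$
Then (1) does not explode.

Suppose also that every compact set $\mathcal C$ is small for $P^0$: there are $t_0>0$ and a nonzero measure $\nu$ with $P^0_{t_0}(u,\cdot)\ge\nu$ for $u\in\mathcal C$. Then the semigroup $P_t$ of (1) has a unique invariant probability measure $\mu$, and for some $C,\lambda>0$,
$$\sup_{|h|\le\mathcal V}|P_th(u)-\mu(h)|\le Ce^{-\lambda t}\mathcal V(u).$$

For example, Theorem 4 applies to $F=y$, $G_0=-x-y$, $\sigma=\mathrm{Id}$, with $\mathcal V=1+|x|^2+|y|^2+x\cdot y$.

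### Sharpness and scope

The exponent 2 in Theorem 1 cannot be lowered. In dimension one, let $\varphi(t)=\sqrt t\log(1/t)$ and $b(t,y)=\varphi'(t)\operatorname{sgn}y$ for small $t$. By the law of the iterated logarithm, both $W+\varphi$ and $W-\varphi$ solve $dY=b\,dt+dW$ up to a positive stopping time. Along both, $\int|b|^qdt<\infty$ for every $q<2$. The example of [LZ] shows that strong solvability can fail even for a drift bounded by a weak-$L^2$ function of time.

Our results do not contain all of the earlier theory. In critical classes, a solution started at an exceptional point can have infinite energy, and [RZ, K, LZ] cover such points when $d_1=0$. The hypoelliptic results need less regularity in $x$. Condition (3) also differs from the Lyapunov condition of [RGW].

### Method

We show that two solutions must spend energy of order at least $1/j$ to move, with a fixed probability, from distance $2^{-j-1}$ to distance $2^{-j}$. Since $\sum1/j=\infty$, finite-energy solutions cannot separate. The cost of one crossing is estimated by comparing weighted occupation densities of the two solutions in Hellinger distance. An entropy inequality controls that distance.

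Several ingredients have precedents. The link between energy and Fisher information goes back to Föllmer [F], and Fisher information is related to separation of trajectories in [BBP]. Pointwise maximal inequalities are used for uniqueness in [CDL, CJ]. Closed systems for moments of the linearized flow appear in [BFGM]. Absorbing a logarithmic loss scale by scale is in the spirit of Davie [D].

## 2. The cost of crossing one scale

Let $\ell=2^{-j}$ with $j\ge2$, and put $L=\log(1/\ell)\ge1$. Let $S_0\le S_1\le\tau\wedge R$ be stopping times such that, for $S_0\le t<S_1$,
$$U_t,U'_t\in B_R,\qquad |U_t-U'_t|\le\ell .$$
Set
$$\zeta=(\zeta^x,\zeta^y)=\frac{U-U'}{\ell},\qquad \mathcal E=\ell+E\int_{S_0}^{S_1}\gamma_t^2\,dt .$$

**Proposition 5.** If $L\mathcal E\le1$, then for every smooth $\psi:\mathbb R^n\to\mathbb R$,
$$\big|E[\psi(\zeta_{S_1})-\psi(\zeta_{S_0})]\big|\le C_\psi\sqrt{L\mathcal E}.$$
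The constant depends only on $\psi$, $R$, $K$ and the dimensions.

Throughout this section we assume $L\mathcal E\le1$. Constants $C$ depend only on $R$, $K$ and the dimensions. Time arguments are usually suppressed. If $d_1=0$, all terms involving $x$ are absent.

### 2.1 Preliminaries

**Occupation measure.** In each dimension fix a probability density $\rho$, supported in the unit ball, which is the square of a smooth function. Then $\int|\nabla\rho|^2/\rho<\infty$. Let $\rho_r$ be its rescaling to radius $r$.

Let $N,N'$ be independent variables with density $\rho$, of the dimensions required below and independent of everything else. Put
$$\mathbf P=1_{S_0\le t<S_1}\,dt\otimes P.$$
Write $\mathbf E$ for integration against $\mathbf P$, and $\|\cdot\|_{\mathbf P}$ for the $L^2(\mathbf P)$ norm. Thus $\mathbf E1\le\mathbf E\gamma\le\mathbf E\gamma^2\le\mathcal E\le1$.

**Weights.** A *weight of frequency* $k\in\mathbb Z^n$ is a function
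$$\phi(\zeta)=2+\cos(k\cdot\zeta+\vartheta),\qquad\vartheta\in\mathbb R .$$
Write $\langle k\rangle=1+|k|$. The constant 2 is a weight of frequency zero.

By cutting off and periodizing, every smooth $\omega$ has an expansion on $B_1$ of the form
$$\omega(\zeta)=\sum_kc_k\cos(k\cdot\zeta+\vartheta_k),\qquad\sum_k\langle k\rangle^2|c_k|\le C\|\omega\|_{C^{n+3}(B_2)}. \tag{4}$$

By Itô's formula, $d\phi(\zeta_t)=\alpha_tdt+\eta_t\cdot dW_t$. By (H1) and (H2), on $[S_0,S_1)$,
$$|\eta|\le C\langle k\rangle\gamma,\qquad\big|\alpha-\ell^{-1}\nabla_y\phi(\zeta)\cdot(G(U)-G(U'))\big|\le C\langle k\rangle^2\gamma^2. \tag{5}$$
In particular,
$$\mathbf E|\alpha|\le C\langle k\rangle^2/\ell,\qquad E[\phi(\zeta_{S_1})-\phi(\zeta_{S_0})]=\mathbf E\alpha. \tag{6}$$

**Freezing the coefficients.** Suppose a real function $\beta$ satisfies $|\beta(u)-\beta(u')|\le|u-u'|(h(u)+h(u'))$ on some set. Following McShane's extension formula, put
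$$\bar\beta(z)=\inf\{\beta(u)+2rh(u):|u-z|\le r\},$$
with value zero if the infimum is not finite. For $u,u'$ within distance $r$ of $z$, we have $\beta(u')+2rh(u')\ge\beta(u)-2rh(u)$. Hence
$$|\bar\beta(z)-\beta(u)|\le2rh(u)\qquad\text{whenever }|u-z|\le r .$$
If $\beta$ and $h$ are Borel and depend on parameters, then $\bar\beta$ is jointly universally measurable. Indeed, the strict sublevel sets of the infimum are projections of Borel sets.

Apply this to the entries of $a$, and project onto the convex set of symmetric matrices between $K^{-1}\mathrm{Id}$ and $K\,\mathrm{Id}$. For each $r>0$ we obtain $\bar a_r$, with values in that set, such that
$$|\bar a_r(z)-a(u)|\le Crg(u)\qquad(u\in B_R,\ |z-u|\le3r). \tag{7}$$

Next apply it to the components of $G$ in the variable $x$, with $(t,y)$ as parameters, and project onto the ball of radius $1/\ell$. This projection moves $G$ by at most $\ell|G|^2$. We obtain $\bar G$ with $|\bar G|\le1/\ell$ such that, for $(x,y)\in B_R$ and $|x'-x|\le2\ell$,
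$$|\bar G(x',y)-G(x,y)|\le C\ell\,g(x,y)^2,\qquad|\bar G(x',y)|\le Cg(x,y). \tag{8}$$
The second bound follows from the first if $g\le1/\ell$, and from $|\bar G|\le1/\ell$ otherwise.

**Hellinger distance.** Put $\delta=\ell^3$ and $Q=[0,R]\times B_{R+1}$. For nonnegative integrable functions of $(t,x,y)$ define
$$\mathsf H(f,f')=\big\|\sqrt{f+\delta}-\sqrt{f'+\delta}\big\|_2,\qquad I(f)=\big\|\nabla_y\sqrt{f+\delta}\big\|_2,$$
$$\|\beta\|_f=\big\|\beta\sqrt{f+\delta}\big\|_{L^2(Q)} .$$
All these norms include integration in time. The function $\mathsf H$ is a metric, and $\mathsf H^2$ is jointly convex. With $\mathsf T_vf(t,x,y)=f(t,x,y-v)$,
$$\mathsf H(f,f')^2\le\|f-f'\|_1,\qquad\mathsf H(f,\mathsf T_vf)\le|v|\,I(f). \tag{9}$$
For $f,f'$ supported in $Q$, the Cauchy–Schwarz and triangle inequalities give
$$\Big|\int\beta(f-f')\Big|\le\mathsf H(f,f')\big(\|\beta\|_f+\|\beta\|_{f'}\big),\qquad\|\beta\|_{f'}\le\|\beta\|_f+\|\beta\|_\infty\mathsf H(f,f'). \tag{10}$$

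### 2.2 An entropy inequality

Let $\phi$ be a weight of frequency $k$, let $V\in\{Y,Y'\}$, and let $0<\varepsilon\le\ell$. Consider two cases:

- **(a)** $\Xi=X$ and $r=\ell$;
- **(b)** $\Xi=(X,X')$ and $r=\varepsilon$.

In case (b), $x$ denotes the doubled variable. Put $Z=(\Xi+rN,V+\varepsilon N')$, and let $f$ be the density of $(t,Z)$ under $\phi(\zeta)\mathbf P$. Explicitly,
$$f(t,z)=E\big[1_{S_0\le t<S_1}\phi(\zeta_t)\kappa_t(z)\big],\qquad\kappa_t(x,y)=\rho_r(x-\Xi_t)\rho_\varepsilon(y-V_t).$$
It is smooth in $z$ and supported in a fixed bounded set.

Set $w=\log(1+f/\delta)$ and $\Lambda=\log(1/\varepsilon)$. Since $f\le C\varepsilon^{-2n}$, $\delta\ge\varepsilon^3$ and $\phi\ge1$,
$$0\le w\le C\Lambda,\qquad\|\nabla_yw(Z)\|_{\mathbf P}\le2I(f),\qquad\int f|\nabla_xw|\le\|\nabla_xf\|_1\le C/r. \tag{11}$$

**Lemma 6.** In case (a),
$$I(f)^2\le C\Big(\Lambda+\langle k\rangle^2+\mathcal E\ell^2/\varepsilon^2+\big|\mathbf E[\alpha\,w(Z)]\big|\Big). \tag{12}$$
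In case (b), $I(f)^2\le C\langle k\rangle^2\Lambda/\varepsilon$.

*Proof.* Evaluate $G$, $\sigma$ and $a$ along the solution to which $V$ belongs. The Itô drift of $\phi(\zeta_t)\kappa_t(z)$ is
$$q_t(z)=\alpha\kappa-\phi\,\dot\Xi\cdot\nabla_x\kappa-(\phi G+\sigma\eta)\cdot\nabla_y\kappa+\tfrac12\phi\,a:\nabla_y^2\kappa .$$
Its martingale part on $[S_0,S_1]$ is square integrable. Hence
$$f(t,z)=p_0(t,z)-p_1(t,z)+\int_0^tE\big[1_{S_0\le s<S_1}q_s(z)\big]ds,$$
where
$$p_i(t,z)=E\big[1_{S_i\le t,\;S_0<S_1}\phi(\zeta_{S_i})\kappa_{S_i}(z)\big].$$
Both $p_i$ are nondecreasing in $t$, and $\int p_0(R,z)dz\le3$. Also $f(0-,z)=f(R,z)=0$.

Let $\Psi(s)=\int_0^s\log(1+v/\delta)dv$. For fixed $z$, the chain rule for functions of bounded variation gives $d\Psi(f)=\tilde w\,df$. Here $0\le\tilde w\le C\Lambda$, and $\tilde w=w$ except at the countably many jump times. Integrate over $[0,R]$, discard the nonpositive contribution of $p_1$, and integrate in $z$. This gives
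$$0\le C\Lambda+\int\mathbf E[w(z)q(z)]\,dz .$$
After integration by parts in $z$,
$$\begin{aligned}\frac12\int\mathbf E\big[\phi\,\nabla_yw(z)\cdot a\nabla_y\kappa(z)\big]dz\le{}&C\Lambda+\mathbf E[\alpha w(Z)]+\mathbf E[\phi\,\dot\Xi\cdot\nabla_xw(Z)]\\&+\mathbf E[(\phi G+\sigma\eta)\cdot\nabla_yw(Z)].\end{aligned}\tag{13}$$

On the left, replace $a$ by $\bar a_r(z)$. In case (b), evaluate $\bar a_r$ at the coordinates of $z$ that correspond to the solution containing $V$. The resulting term is
$$\frac12\int\nabla_yw\cdot\bar a_r\nabla_yf\ \ge\ \frac2K\,I(f)^2 .$$
In both cases (7) applies on the support of $\kappa$. By (11) and the independence of $N'$, the replacement error is at most
$$C\frac r\varepsilon\,\mathbf E\big[\gamma\,|\nabla\log\rho(N')|\,|\nabla_yw(Z)|\big]\le C\frac r\varepsilon\sqrt{\mathcal E}\,I(f).$$
By (5) and (11), the last term of (13) is at most $C\langle k\rangle I(f)$. Young's inequality now yields
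$$I(f)^2\le C\Big(\Lambda+\langle k\rangle^2+\mathcal Er^2/\varepsilon^2+|\mathbf E[\alpha w(Z)]|+|\mathbf E[\phi\,\dot\Xi\cdot\nabla_xw(Z)]|\Big).$$

In case (b), $\dot\Xi$ is bounded, and (6) and (11) finish the proof.

In case (a), extend $F$ from $B_R$ to a Lipschitz function on $\mathbb R^n$. Since $|U-Z|\le3\ell$, replacing $\dot\Xi=F(U)$ by $F(Z)$ costs at most $C$, by (11). The remaining term is
$$\int f\,F\cdot\nabla_xw=\int F\cdot\nabla_x(f-\delta w)=-\int(f-\delta w)\operatorname{div}_xF .$$
It is bounded by $C$, because $0\le f-\delta w\le f$. ∎

### 2.3 Fisher information controls Hellinger distance

Put $\hat X=X+\ell N$. For a bounded function $\omega$ on $B_1$, let $f_\omega^{V,\varepsilon}$ be the density of $(t,\hat X,V+\varepsilon N')$ under $\omega(\zeta)\mathbf P$. It is linear in $\omega$ and supported in $Q$. The same $\hat X$ is used for both choices of $V$.

**Lemma 7.** For every weight $\phi$, the density $f_\phi^{V,0}$ exists, and
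$$\mathsf H\big(f_\phi^{V,\ell^6},f_\phi^{V,0}\big)\le C\langle k\rangle\ell .$$

*Proof.* Write $f^\varepsilon=f_\phi^{V,\varepsilon}$ and let $\varepsilon\le\ell^6$. Let $h$ be the density in case (b). By Cauchy–Schwarz and Lemma 6,
$$\|\nabla_yh\|_1\le CI(h)\le C\langle k\rangle\varepsilon^{-2/3}.$$
Integrate out the variable corresponding to $X'$, and convolve in $x$ with $\rho_\ell$. The result $\tilde f$ satisfies the same $L^1$ gradient bound. It is an average of $x$-translates of $f^\varepsilon$ by vectors of length at most $\varepsilon$, so
$$\|\tilde f-f^\varepsilon\|_1\le\varepsilon\|\nabla_xf^\varepsilon\|_1\le C\varepsilon/\ell\le C\varepsilon^{1/3}.$$
Therefore $\|\mathsf T_vf^\varepsilon-f^\varepsilon\|_1\le C\langle k\rangle\varepsilon^{1/3}$ for $|v|\le2\varepsilon$.

With convolution in $y$,
$$f^\varepsilon*\rho_{\varepsilon/2}=f^{\varepsilon/2}*\rho_\varepsilon. \tag{14}$$
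It follows that $\|f^\varepsilon-f^{\varepsilon/2}\|_1\le C\langle k\rangle\varepsilon^{1/3}$. So $f^\varepsilon$ converges in $L^1$ along dyadic $\varepsilon\to0$, and the limit is necessarily the density $f^0$. Summing gives $\|f^{\ell^6}-f^0\|_1\le C\langle k\rangle\ell^2$. Now use (9). ∎

Let $\mathcal S$ be the set of powers of 2 in $[\ell^6,\ell]$. It has at most $CL$ elements. Define
$$A_\varepsilon=\sup_{\phi,V}\frac{I(f_\phi^{V,\varepsilon})}{\langle k\rangle}\quad(\varepsilon\in\mathcal S),\qquad D=\sup\frac{\mathsf H\big(f_\phi^{V,\varepsilon},f_\phi^{V',\varepsilon'}\big)}{\ell\langle k\rangle}.$$
The second supremum is over all weights $\phi$, all $V,V'\in\{Y,Y'\}$ and all $\varepsilon,\varepsilon'\in\mathcal S\cup\{0\}$. The numbers $A_\varepsilon$ are finite by (6), (11) and (12). The number $D$ is finite by (9).

**Lemma 8.** $\displaystyle D\le C\Big(1+\sum_{\varepsilon\in\mathcal S}\frac\varepsilon\ell A_\varepsilon\Big)$.

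*Proof.* By (9), (14) and convexity, whenever $\varepsilon,\varepsilon/2\in\mathcal S$,
$$\mathsf H\big(f_\phi^{V,\varepsilon},f_\phi^{V,\varepsilon/2}\big)\le\langle k\rangle\varepsilon(A_\varepsilon+A_{\varepsilon/2}).$$
In view of Lemma 7, it remains to prove
$$\mathsf H\big(f_\phi^{Y,\ell},f_\phi^{Y',\ell}\big)\le C\ell\langle k\rangle A_\ell. \tag{15}$$

Let $\Gamma$ be the standard Gaussian measure on $\mathbb R^d$. Put
$$\omega_v(\zeta)=\exp\big(v\cdot\zeta^y-|\zeta^y|^2/2\big),\qquad h_v=f^{Y',\ell}_{\phi\omega_v}.$$
Since $Y=Y'+\ell\zeta^y$, a shift of the Gaussian variable gives
$$\int\mathsf T_{\ell v}f_\phi^{Y,\ell}\,\Gamma(dv)=\int\mathsf T_{\ell v}h_v\,\Gamma(dv),\qquad f_\phi^{Y',\ell}=\int h_v\,\Gamma(dv).$$
The triangle inequality, joint convexity and (9) therefore give
$$\mathsf H\big(f_\phi^{Y,\ell},f_\phi^{Y',\ell}\big)\le C\ell\,I\big(f_\phi^{Y,\ell}\big)+\ell\Big(\int|v|^2I(h_v)^2\,\Gamma(dv)\Big)^{1/2}. \tag{16}$$

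To bound $I(h_v)$, consider the seminorm
$$[\omega]=\Big\|\nabla_yf_\omega^{Y',\ell}\Big/\sqrt{f_1^{Y',\ell}+\delta}\Big\|_2 .$$
Weights are at most 3, so $[\phi]\le C\langle k\rangle A_\ell$ for every weight. Subtracting the constant weight 2 gives the same bound for $\cos(k\cdot\zeta+\vartheta)$. Expand $\omega_v$ by (4) and use the product formula for cosines. This yields
$$[\phi\omega_v]\le Ce^{C|v|}\langle k\rangle A_\ell .$$
Also $h_v+\delta\ge e^{-|v|-1}\big(f_1^{Y',\ell}+\delta\big)$. Hence $I(h_v)\le Ce^{C|v|}\langle k\rangle A_\ell$, and (16) implies (15). ∎

### 2.4 Hellinger distance controls the drift difference

**Lemma 9.** For every weight,
$$|\mathbf E\alpha|\le C\langle k\rangle^2\big(\mathcal E+\sqrt{\mathcal E}\,D\big). \tag{17}$$
In case (a) of Lemma 6, for $\varepsilon\in\mathcal S$,
$$|\mathbf E[\alpha w(Z)]|\le CL\langle k\rangle^2\big(\mathcal E+\sqrt{\mathcal E}\,(A_\varepsilon+D)\big). \tag{18}$$

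*Proof.* Put $Z_1=(\hat X,Y)$ and $Z_2=(\hat X,Y')$. By (5) and (8), $|\bar G(Z_i)|\le C\gamma$ and
$$\big|\alpha-\ell^{-1}\nabla_y\phi(\zeta)\cdot(\bar G(Z_1)-\bar G(Z_2))\big|\le C\langle k\rangle^2\gamma^2 .$$
For every weight $\phi$ and both choices of $V$,
$$\|\bar G\|^2_{f_\phi^{V,0}}\le C\,\mathbf E\gamma^2+C\delta\ell^{-2}\le C\mathcal E .$$

Write $k=(k^x,k^y)$. Then $\nabla_y\phi=(\tilde\phi-2)k^y$, where $\tilde\phi$ is a weight of frequency $k$. Let $h$ be any bounded Borel function of $(t,x,y)$. Apply (10) to $h\bar G$, once with the weight $\tilde\phi$ and once with the weight 2. We get
$$\big|\mathbf E\big[\nabla_y\phi(\zeta)\cdot\big((h\bar G)(Z_1)-(h\bar G)(Z_2)\big)\big]\big|\le C\langle k\rangle^2\|h\|_\infty\sqrt{\mathcal E}\,\ell D .$$
Consequently,
$$|\mathbf E[\alpha h(Z)]|\le C\langle k\rangle^2\|h\|_\infty\big(\mathcal E+\sqrt{\mathcal E}D\big)+C\langle k\rangle\frac{\sqrt{\mathcal E}}\ell\sum_{i=1}^2\|h(Z)-h(Z_i)\|_{\mathbf P}. \tag{19}$$
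Taking $h=1$ proves (17).

Now take $h=w=\log(1+f/\delta)$ with $f=f_\phi^{V,\varepsilon}$. Then $0\le w\le CL$. Put $s=\sqrt{f+\delta}$, and let $\mathcal M$ be the Hardy–Littlewood maximal function in $y$ of $|\nabla_ys|$. We use two classical facts: $\|\mathcal M\|_2\le CI(f)$, and
$$|s(p)-s(p')|\le C|p-p'|\big(\mathcal M(p)+\mathcal M(p')\big)$$
for points $p,p'$ with the same $(t,x)$. The latter holds everywhere, since $s$ is smooth in $y$.

Set $\beta=\min(1,\ell\mathcal M/s)$. For $\lambda\ge1$ we have $\log\lambda\le(1+\log\lambda)(1-1/\lambda)$. Apply this to the ratio of the larger to the smaller of $s(p)$ and $s(p')$. For $|p-p'|\le2\ell$ it gives
$$|w(p)-w(p')|\le CL\,\frac{|s(p)-s(p')|}{\max(s(p),s(p'))}\le CL\big(\beta(p)+\beta(p')\big).$$
This applies to $p=(t,Z)$ and $p'=(t,Z_i)$.

Since $\phi\ge1$,
$$\|\beta(Z)\|_{\mathbf P}\le\|\beta\|_f\le\ell\|\mathcal M\|_2\le C\ell\langle k\rangle A_\varepsilon .$$
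By the second inequality in (10),
$$\|\beta(Z_i)\|_{\mathbf P}\le\|\beta\|_f+\ell\langle k\rangle D .$$
Thus $\|w(Z)-w(Z_i)\|_{\mathbf P}\le CL\ell\langle k\rangle(A_\varepsilon+D)$. Inserting this in (19) proves (18). ∎

### 2.5 Proof of Proposition 5

Insert (18) in (12), divide by $\langle k\rangle^2$, and take the supremum. Since $\Lambda\le6L$ and $L\sqrt{\mathcal E}\le\sqrt L$,
$$A_\varepsilon^2\le C\big(L+\mathcal E\ell^2/\varepsilon^2+\sqrt L\,(A_\varepsilon+D)\big).$$
As $A_\varepsilon$ is finite,
$$A_\varepsilon\le C\big(\sqrt L+\sqrt{\mathcal E}\,\ell/\varepsilon+L^{1/4}\sqrt D\big).$$
We have $\sum_{\varepsilon\in\mathcal S}\varepsilon/\ell\le2$ and $|\mathcal S|\le CL$. Lemma 8 therefore gives
$$D\le C\big(\sqrt L+L\sqrt{\mathcal E}+L^{1/4}\sqrt D\big).$$
As $D$ is finite, $D\le C\sqrt L$. By (6) and (17), every weight satisfies
$$\big|E[\phi(\zeta_{S_1})-\phi(\zeta_{S_0})]\big|\le C\langle k\rangle^2\sqrt{L\mathcal E}.$$
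On $\{S_0<S_1\}$, both $\zeta_{S_0}$ and $\zeta_{S_1}$ lie in $B_1$. On the complement they are equal. Expanding $\psi$ by (4) completes the proof. ∎

## 3. Proofs of Theorem 1 and Corollary 2

**Theorem 1, part 2.** Let
$$\tau_j=\tau\wedge\inf\{t:|U_t-U'_t|\ge2^{-j}\}.$$
For $i\le j<J$, let $\mathcal E_j$ be the quantity $\mathcal E$ for $\ell=2^{-j}$, $S_0=\tau_{j+1}$ and $S_1=\tau_j$. The intervals $[\tau_{j+1},\tau_j)$ are disjoint, so $\sum_j\mathcal E_j\le1+M$. Since $\sum_{j=i}^{J-1}1/j\ge\log(J/i)$, some $j$ in this range satisfies
$$j\,\mathcal E_j\le\frac{1+M}{\log(J/i)} .$$
If the right side exceeds 1, then (2) is trivial. Otherwise Proposition 5 applies at this $j$.

Choose a smooth $\psi\ge0$ that vanishes on $B_{1/2}$ and equals 1 on the unit sphere. Since $|U_0-U_0'|\le2^{-j-1}$, we have $\psi(\zeta_{S_0})=0$. On the event in (2), $\psi(\zeta_{S_1})=1$. This proves (2).

**Theorem 1, part 1.** Replace $\tau$ by
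$$\tau^R=\tau\wedge R\wedge\inf\Big\{t:\ |U_t|\vee|U'_t|\vee\int_0^t\gamma_s^2ds\ge R\Big\}.$$
Apply (2) with $M=R$. Let $J\to\infty$ and then $i\to\infty$. This shows $U=U'$ on $[0,\tau^R]$. By finite energy, almost surely $\tau^R=\tau$ for all large $R$.

The Yamada–Watanabe construction [KS, §5.3.D] places two weak solutions with the same initial law on one space, with common initial value and Brownian motion. It preserves the law of each solution, and hence finite energy. The usual argument therefore gives uniqueness in law and strong solvability within the finite-energy class. ∎

**Corollary 2.** We use the superposition principle [T, Theorem 2.5]. It states that a weakly continuous probability solution of a Fokker–Planck equation, with coefficients integrable against $\mu_t\,dt$, is the family of marginals of a solution of the martingale problem. This yields a weak solution of (1) with $E\int_0^Tg(t,U_t)^2dt<\infty$, and Theorem 1 applies.

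Now let $b\in L^2$ be divergence free, and fix a bounded, strictly positive probability density $\mu_0$. Solve the Fokker–Planck equation with mollified drifts. These drifts are divergence free, so the solutions are bounded by $\|\mu_0\|_\infty$.

A weak-* limit solves the equation with drift $b$ and satisfies
$$\int_0^T\!\!\int|b|^2\mu_t\le\|\mu_0\|_\infty\|b\|_2^2 .$$
Testing against cutoffs shows that it conserves mass and has a weakly continuous version. We thus obtain a finite-energy weak solution with initial density $\mu_0$. Conditioning on $Y_0$ gives one from almost every point, and Theorem 1 applies to each of them. ∎

## 4. Proofs of Theorems 3 and 4

### A reference diffusion

Assume (H) and (K). Then $g\in L^2_{\rm loc}((0,\infty)\times\mathbb R^d)$. By (H2) and [H], $a$ is weakly differentiable in $y$ with $|\nabla a|\le Cg$. Choose a Borel version of $b_*=\frac12\operatorname{div}a$ with $|b_*|\le Cg$ everywhere.

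Let $a_i$ be space-time mollifications of $a$. By Aronson's theorem [A], the diffusions generated by $\frac12\operatorname{div}(a_i\nabla)$ have transition densities bounded by
$$C(t-s)^{-d/2}e^{-c|z-y|^2/(t-s)},$$
with constants depending only on $d$ and the ellipticity bounds. For a fixed starting point their laws are therefore tight. Under any limit law $P^*$, the conditional law of $Y_t$ given the path up to time $s$ obeys the same bound, with $y=Y_s$.

We have $a_i\to a$ and $\nabla a_i\to\nabla a$ in $L^1_{\rm loc}$ at positive times, and the marginal densities are uniformly bounded away from time zero. Hence $P^*$ solves the martingale problem for $\frac12a:\nabla^2+b_*\cdot\nabla$ on $[s,\infty)$ for every $s>0$. By (K), $E^*\int_0^1g(t,Y_t)^2dt<\infty$, so we may let $s\to0$. On an extension of the space,
$$dY=b_*\,dt+\sigma\,dW^* .$$

By (K) and the Gaussian bound, the conditional expectation of $\int_s^{s+h}g^2dt$ given the path up to time $s$ tends to zero with $h$, uniformly for $s\le T$. Khasminskii's lemma then gives
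$$E^*\exp\Big(\lambda\int_0^Tg(t,Y_t)^2dt\Big)\le C(\lambda,T)\qquad\text{for all }\lambda,T>0, \tag{20}$$
uniformly in the starting point.

### Proof of Theorem 3

Multiply $F$ and $G$ by a smooth compactly supported cutoff equal to 1 on $B_R$, and call the results $F_R,G_R$. These coefficients satisfy (H).

Under $P^*$, define $X$ by the Lipschitz equation $\dot X=F_R(t,X,Y)$. On $[0,T]$ the process
$$\theta=\sigma^*a^{-1}(G_R-b_*)$$
satisfies $|\theta|\le C_{R,T}\,g$. By (20), Novikov's condition holds. Moreover, the Girsanov density and its inverse have moments of all orders, uniformly in the starting point.

Under the new measure, $(X,Y)$ solves the truncated equation on $[0,T]$ with finite expected energy. By Theorem 1 this solution is strong, and the solutions for different $R$ and $T$ agree until they leave the smaller ball. Patching them gives a strong solution up to explosion. Uniqueness follows from Theorem 1 by localization. ∎

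### Proof of Theorem 4

**Lyapunov estimate.** Let $\tau_R$ be the exit time from $B_R$. Fix $T$, and put $\tau=t\wedge\tau_R$ with $t\le T$.

In the construction above, the relative entropy of the new measure with respect to $P^*$ on $\mathcal F_\tau$ is
$$\frac12E\int_0^\tau|\theta|^2ds\le C_1E\int_0^\tau(|G_0|^2+g^2)\,ds<\infty,$$
with $C_1$ independent of $R$. The entropy inequality and (20) give
$$\lambda E\int_0^\tau g^2ds\le C_1E\int_0^\tau(|G_0|^2+g^2)\,ds+\log C(\lambda,T).$$
Taking $\lambda$ large, for every $\varepsilon>0$ we obtain
$$E\int_0^\tau g^2ds\le\varepsilon\,E\int_0^\tau|G_0|^2ds+C_{\varepsilon,T}.$$

Also $b\cdot\nabla_y\mathcal V\le c_0|\nabla_y\mathcal V|^2+Cg^2$. Itô's formula and (3), with $\varepsilon$ small, therefore give
$$E\mathcal V(U_\tau)+c_0E\int_0^\tau\mathcal V(U_s)\,ds\le\mathcal V(u)+C_T. \tag{21}$$
Hence $P(\tau_R\le T)\to0$ as $R\to\infty$, locally uniformly in the starting point $u$. So there is no explosion. The same holds for $b=0$.

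Together with (2), this shows that $u\mapsto P_t(u,\cdot)$ is weakly continuous. The finite-energy class is stable under time shifts and conditioning on the past. Uniqueness in law in that class therefore gives the Markov property.

By (21) and Fatou's lemma,
$$P_t\mathcal V+c_0\int_0^tP_s\mathcal V\,ds\le\mathcal V+C\qquad(t\le1).$$
In particular $P_1\mathcal V=P_sP_{1-s}\mathcal V\le P_s\mathcal V+C$ for $s\le1$. It follows that $(1+c_0)P_1\mathcal V\le\mathcal V+C$. Iterating, there is $C_2$ such that
$$P_t\mathcal V\le\tfrac12\mathcal V+C_2\qquad\text{for all large integers }t. \tag{22}$$

**Overlap of transition laws.** Let $\mathcal C=\{\mathcal V\le8C_2\}$. Take $t_0$ and $\nu$ as in the hypothesis, and let $m_0$ be the mass of $\nu$. Choose $R$ so that the solution with $b=0$, started anywhere in $\mathcal C$, leaves $B_R$ by time $t_0$ with probability at most $m_0/4$.

The two truncated equations, with and without $b$, are obtained from the same $P^*$. Their mutual densities therefore have uniformly bounded moments. For a Borel set $A$, apply Cauchy–Schwarz on the event $\{U_{t_0}\in A,\ \tau_R>t_0\}$. This gives
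$$P_{t_0}(u,A)\ge c\,\big(\nu(A)-m_0/4\big)_+^2,\qquad u\in\mathcal C.$$
One of $\nu(A)$ and $\nu(A^c)$ is at least $m_0/2$. Hence, for $u,u'\in\mathcal C$,
$$P_{t_0}(u,A)+P_{t_0}(u',A^c)\ge c_1:=cm_0^2/16 .$$
Thus $|P_t(u,\cdot)-P_t(u',\cdot)|$ has mass at most $2-2c_1$ for $t=t_0$, and so for all $t\ge t_0$.

**Conclusion.** We follow the proof of Harris' theorem in [HM]. Fix $t\ge t_0$ satisfying (22), put $\beta=c_1/(6C_2)$, and write $\Sigma=\mathcal V(u)+\mathcal V(u')$. Then
$$\int(1+\beta\mathcal V)\,d|P_t(u,\cdot)-P_t(u',\cdot)|\le\begin{cases}2-c_1,&\Sigma\le8C_2,\\ 2+\frac34\beta\Sigma,&\Sigma>8C_2.\end{cases}$$
In both cases the right side is at most $q(2+\beta\Sigma)$ for a fixed $q<1$. So $P_t$ is a strict contraction on probability measures with finite $\mathcal V$-moment, in the total variation norm weighted by $1+\beta\mathcal V$.

Its unique fixed point $\mu$ is invariant for the whole semigroup. Intermediate times are covered by (21), which gives the stated convergence. Convergence from every starting point excludes any other invariant probability measure. ∎
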